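\documentclass[12pt]{amsart}
\usepackage{amsthm,amssymb}
\usepackage[colorlinks]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\PGL}{\mathrm{PGL}}
\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\GaL}{\Gamma\mathrm{L}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Irr}{\mathrm{Irr}}
\newcommand{\IBr}{\mathrm{IBr}}
\newcommand{\fix}{\mathrm{fix}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\bC}{\mathbf{C}}
\newcommand{\bF}{\mathbf{F}}
\newcommand{\bO}{\mathbf{O}}
\newcommand{\bZ}{\mathbf{Z}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\Al}{\mathsf{A}}
\newcommand{\Sy}{\mathsf{S}}
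\newcommand{\ov}{\overline}

\begin{document}

\title{On a question of Robinson}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 20E45, 20C20; Secondary 20C15, 20D06}
\keywords{Conjugacy classes, nilpotent injectors, $k(GV)$-problem, largest character degree}

\begin{abstract}
Let $G$ be a finite group whose Fitting subgroup contains its centralizer. We prove that the number of conjugacy classes of $G$ is at most the order of a nilpotent injector of $G$, with no restriction on the composition factors. This answers a question of G.\,R.~Robinson. The main step extends the $k(GV)$ theorem to arbitrary linear groups: if $H$ acts faithfully on a finite vector space $V$ of characteristic $p$, then the numbers of $p$-regular classes of the vector stabilizers, summed over the orbits, add up to at most $|V|$.
\end{abstract}
\maketitle

\section{Introduction}

For a finite group $G$, write $k(G)$ for the number of conjugacy classes, $b(G)$ for the largest irreducible character degree, and $\bF(G)$ and $\bF^*(G)$ for the Fitting and generalized Fitting subgroups. Since $|G|\le k(G)b(G)^2$, a subgroup of order at least $k(G)$ has index at most $b(G)^2$. Cossey, Halasi, Mar\'oti and Nguyen~\cite{CHMN} used this in their work on Gluck's conjecture, a proof of which has since been given by Zhang~\cite{Zhang}. They showed that $k(G)\le|G|_\pi$ if $G$ is $\pi$-solvable, where $\pi$ is the set of primes dividing $|\bF^*(G)|$. They also asked for a nilpotent subgroup of index at most $b(G)^2$.

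Behind these statements lies the problem of bounding $k(G)$ by the order of a nilpotent subgroup. Liebeck and Pyber~\cite{LP} found a solvable subgroup of order at least $k(G)$ in every finite group and asked for a nilpotent one. Call $G$ \emph{constrained} if $\bC_G(\bF(G))\le\bF(G)$. In such a group there is a natural candidate: the maximal nilpotent subgroups containing $\bF(G)$ are conjugate, and they are the \emph{nilpotent injectors} of $G$~\cite{Mann}. Thompson asked whether their order bounds $k(G)$ when $G$ is solvable. Robinson studied this in~\cite{Rob}, and he asked the same question for all constrained groups (see~\cite{Yan}). Thompson's question was recently settled by Yan~\cite{Yan}, who also treats constrained groups under local solvability assumptions. Our first result answers Robinson's question in full.

\begin{theorem}\label{thm:inj}
Let $G$ be a finite constrained group and $I$ a nilpotent injector of $G$. Then $k(G)\le|I|$.
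\end{theorem}

\begin{corollary}\label{cor}
Every finite constrained group $G$ has a nilpotent subgroup which contains $\bF(G)$ and has index at most $b(G)^2$.
\end{corollary}

\begin{proof}
We have $|G:I|\le|G|/k(G)\le b(G)^2$.
\end{proof}

Thus the question of Liebeck and Pyber has a positive answer for constrained groups. Some hypothesis is needed, because $\PGL_2(11)$ has $13$ classes and no nilpotent subgroup of order greater than $12$.

When $\bF(G)$ is a $p$-group, Theorem~\ref{thm:inj} is Brauer's inequality $k(B)\le|D|$ for the unique $p$-block of $G$. Its $p$-solvable case amounts to the $k(GV)$ theorem~\cite{GMRS}: if $H$ is a $p'$-group acting faithfully on a finite $\FF_p$-space $V$, then $k(HV)=\sum_vk(H_v)\le|V|$, where $v$ runs over orbit representatives. Without coprimeness this fails, already for $\GL_2(2)$; see Guralnick and Tiep~\cite{GT} for the resulting non-coprime problem. We show that the inequality survives for all linear groups if $k$ is replaced by the number $l$ of $p$-regular classes.

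\begin{theorem}\label{thm:mod}
Let $V$ be a finite vector space of characteristic $p$ and let $H$ be any subgroup of $\GL(V)$. Then
\[\sum_v l(H_v)\le|V|,\]
where $v$ runs over representatives of the $H$-orbits on $V$.
\end{theorem}

Equality holds for Singer cycles, and the sum is $q^d-q^{d-2}$ for $\GL_d(q)$ with $d\ge2$. Malle, Navarro and Robinson~\cite{MNR} have studied the related problem of comparing $l(G)$ with class numbers of $p'$-subgroups.

As a further consequence, the $\pi$-solvability assumption in the class number bound of~\cite{CHMN} can be dropped.

\begin{theorem}\label{thm:pi}
Let $G$ be any finite group and $\pi$ the set of primes dividing $|\bF^*(G)|$. Then $k(G)\le|G|_\pi$.
\end{theorem}

The proof of Theorem~\ref{thm:mod} uses the $k(GV)$ theorem and the classification of finite simple groups, notably through a theorem of Garzoni and Gill~\cite{GG}. Its main idea is to view the inequality for proper subgroups as a constraint on a sum over commuting pairs. This reduces the imprimitive case to pairs fixing at most one block. With the Cauchy--Schwarz inequality it also replaces class numbers of unknown stabilizers by a count of orbits. Classes, maximal subgroups and minimal representation degrees of individual small groups are taken from~\cite{Atlas,HM,JLPW} without further comment.

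Section~\ref{sec:pairs} sets up the counting and introduces a minimal counterexample to Theorem~\ref{thm:mod}. Section~\ref{sec:imp} shows that it is primitive, and Sections~\ref{sec:tensor}--\ref{sec:simple} eliminate the primitive groups. Theorems~\ref{thm:inj} and~\ref{thm:pi} are deduced in Section~\ref{sec:inj}.

\section{Commuting pairs}\label{sec:pairs}

Fix a prime $p$. Let a finite group act on a finite set $V$, and let $N$ be a normal subgroup. Write $o(N,V)$ for the number of $N$-orbits on $V$. Let $\cO=\cO(N,V)$ be the set of $N$-orbits on pairs $(v,\psi)$ with $v\in V$ and $\psi\in\IBr(N_v)$. Put
\[\lambda(N,V)=|\cO|=\sum_vl(N_v),\]
and let $f(g)$ be the number of fixed points of an element $g$ on $\cO$. For $x,y$ with $[x,y]\in N$, put
\[t(N;x,y)=t(N,V;x,y)=\frac1{|N|}\sum|\bC_V(x')\cap\bC_V(y')|,\]
summed over commuting $x'\in Nx$ and $y'\in Ny$ with $x'$ $p$-regular. This is the number of $y$-stable $N$-orbits on pairs $(x',v)$, where $x'\in Nx$ is $p$-regular and fixes $v$. In particular $t(N;1,1)=\lambda(N,V)$. The next lemma is a version of arguments of Gallagher~\cite{Gal}.

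\begin{lemma}\label{lem:t}
\begin{enumerate}
\item $t(N;x,y)$ is at most the number of points of $\cO$ fixed by $x$ and $y$. Equality holds if $x\in N$. It also holds if $Nx$ is $p$-regular and $Ny$ is a power of $Nx$ times a $p$-element.
\item Suppose that $V=V_1\times V_2$, and that $K\le N$ is normal in $\langle N,x,y\rangle$ and acts trivially on $V_1$. Then
\[t(N,V;x,y)\le t(N/K,V_1;x,y)\cdot\max t(K,V_2;x',y'),\]
where $x'\in Nx$, $y'\in Ny$ and $[x',y']\in K$.
\end{enumerate}
\end{lemma}

\begin{proof}
Only the $N$-orbits on $V$ stable under $x$ and $y$ contribute. Passing to a point stabilizer, we may assume in (1) that $V$ is a point. Then $t(N;x,y)$ is the trace of $y$ on the space of $N$-invariant functions on the $p$-regular elements of $Nx$. This space is zero unless $Nx$ is $p$-regular. In that case, extend each $x$-invariant $\psi\in\IBr(N)$ to $N\langle x\rangle$. By Clifford theory the restrictions of these extensions to $Nx$ form a basis, which $y$ permutes up to roots of unity of order prime to $p$. The root attached to a $y$-invariant $\psi$ is $1$ if $x\in N$, if $y$ is a power of $x$, or if $Ny$ is a $p$-element. This proves (1). For (2), sort the pairs $(x',y')$ by their images modulo $K$.
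\end{proof}

Let $N\trianglelefteq H$ and $A=H/N$. By a \emph{pair} in $A$ we mean a commuting pair $\varphi=(x,y)$ with $x$ $p$-regular. There are $|A|l(A)$ of them, and we write $t(\varphi)=t(N;x,y)$. For $N\le K\le H$, the sum of $t(\varphi)$ over the pairs in $K/N$ is $|K:N|\lambda(K,V)$. Summing over conjugates gives
\begin{equation}\label{eq:test}
\sum_\varphi\fix_{H/K}(\varphi)\,t(\varphi)=|A|\,\lambda(K,V),
\end{equation}
where $\fix$ counts common fixed points. The case $K=H$ and Lemma~\ref{lem:t} give
\begin{equation}\label{eq:gal}
\lambda(H,V)\le l(A)\lambda(N,V),\qquad
\lambda(H,V)\le o(A,\cO)+\sum_{x\ne1}f(x),
\end{equation}
where $x$ runs over the $p$-regular classes of $A$.

\emph{From now until the end of Section~\ref{sec:simple}, $(H,V)$ is a counterexample to Theorem~\ref{thm:mod}, over $\FF_p$, with first $M=|V|$ and then $|H|$ minimal.} In particular $l(K)<|W|$ whenever $K\le\GL(W)$ and $1<|W|<M$.

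The group $H$ is not $p$-solvable. Otherwise each $p$-regular element is conjugate into a Hall $p'$-subgroup $K$, and $\lambda(H,V)\le\lambda(K,V)=k(KV)\le M$.

The module $V$ is irreducible. Indeed, replacing $V$ by $W\oplus V/W$ can only enlarge fixed spaces. The kernel of the new action is a $p$-group, and factoring it out does not change $\lambda$. If $0\ne W\ne V$, Lemma~\ref{lem:t}(2) and minimality then give $\lambda(H,V)\le M$.

Suppose that $V=V_1\oplus V_2$ as a module for $N\le H$, with $V_1\neq0$ and $N$ faithful on $V_2$. Applying minimality to the stabilizers of vectors of $V_1$, we get
\begin{equation}\label{eq:orb}
\lambda(N,V)\le o(N,V_1)\,|V_2|.
\end{equation}

\begin{lemma}\label{lem:key}
If $N\trianglelefteq H$ and $A=H/N$, then $M<l(A)\,o(A,\cO(N,V))$.
\end{lemma}

\begin{proof}
Put $\lambda=\lambda(H,V)$. By minimality $\lambda(K,V)\le\lambda$ for all $K\le H$. Apply \eqref{eq:test} to each orbit of $A$ on $\cO$. With Lemma~\ref{lem:t}(1) this gives
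\[\sum_\varphi t(\varphi)^2\le\sum_\varphi\fix_{\cO}(\varphi)\,t(\varphi)\le|A|\,o(A,\cO)\,\lambda.\]
By the Cauchy--Schwarz inequality the left side is at least $(|A|\lambda)^2/(|A|l(A))$. Hence $M<\lambda\le l(A)\,o(A,\cO)$.
\end{proof}

We shall also use the following published results.
\begin{itemize}
\item A permutation group of degree $n$ has at most $2^{n-1}$ classes~\cite{LP}, and at most $k(\Sy_n)$ if it is primitive~\cite[Section 3]{GM}.
\item If $A$ is almost simple with socle $S$, then $k(A)\le|A|^{0.41}$~\cite{FG}. Also $k(A)\le|S|/8$, by~\cite[Lemma 3.1]{GG}.
\item Every finite group $X$ satisfies $k(X)^2\le|X|\,k(\bF(X))$~\cite[Theorems 4, 9 and 10]{GR}.
\item A solvable completely reducible subgroup of $\GL(W)$ has order at most $|W|^{9/4}$, and at most $|W|^2/2$ if its order is prime to $3$~\cite[Theorem 3.5]{MW}.
\end{itemize}

\section{Imprimitive groups}\label{sec:imp}

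Let $\Pi(Y)$ denote the product of $l(S)$ over the composition factors $S$ of $Y$.

\begin{lemma}\label{lem:Pi}
\begin{enumerate}
\item Let $L$ be a subdirect subgroup of $Y_1\times\dots\times Y_r$, invariant under an automorphism $g$ which permutes the factors cyclically. Then $g$ fixes at most $\Pi(Y_1)$ $p$-regular classes of $L$.
\item If $p$ is odd, every finite group $Y$ has a solvable $p'$-subgroup of order at least $\Pi(Y)$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Suppose that $Y_1$ has a proper nontrivial characteristic subgroup $D_1$, with images $D_i\le Y_i$. Apply Lemma~\ref{lem:t}(2) and induction to $L\cap\prod D_i$, whose first projection is normal in $D_1$. So we may assume $Y_1=S^j$ with $S$ simple. If $S$ is abelian, the claim holds because $\bC_L(x)$ embeds in $Y_1$ for $x\in Lg$. Otherwise $L$ is a direct power of $S$, and $g$ has at most $j$ cycles on its simple factors.

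(2) Each nonabelian simple group $S$ has a solvable $p'$-subgroup $K_S$ of order at least $l(S)$ whose conjugacy class is $\Aut(S)$-stable. We list a choice.
\begin{itemize}
\item For $S$ of Lie type in characteristic $r\ne p$, take a Hall $p'$-subgroup of a Borel subgroup. The bounds in~\cite{FG} and the class numbers of the small groups give $k(S)\le|S|_r$, unless $S=\SL_2(2^j)$. In that case $k(S)=2^j+1$, and either $l(S)\le2^j$ or the whole Borel subgroup is a $p'$-group.
\item For $\Al_n$ with $n\ge6$, the sporadic groups and the Tits group, take a Sylow $2$-subgroup. Its order is at least $k(S)$, except for $\Al_7$ and $J_1$. For $\Al_7$ use a Sylow $3$-subgroup instead if $p\ne3$. For $J_1$ use a Sylow $19$-subgroup, or a Sylow $2$-normalizer if $p=19$.
\item In characteristic $p$ we have $l(S)\le q^n$, where $q$ is the field parameter and $n$ is the untwisted rank. For linear groups take a Hall $p'$-subgroup of the normalizer of a Singer torus. Otherwise take a maximal torus containing a Sylow $\Phi_2$-torus, extended by a Sylow $2$-subgroup of its relative Weyl group. For $\PSU_3(q)$ with $p\ne3$, extend by the whole Weyl group. The order formulas give $|K_S|\ge q^n$.
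\end{itemize}
Let $T$ be minimal normal in $Y$, and take $K/T\le Y/T$ by induction. If $T$ is abelian, use a Hall $p'$-subgroup of $K$. If $T=S^j$, the normalizer of $K_S^j$ in $K$ covers $K/T$. A subgroup of this normalizer which is minimal subject to covering $K/T$ is a solvable $p'$-group. Its product with $K_S^j$ is as required.
\end{proof}

\begin{lemma}\label{lem:cycle}
Let $r$ be a prime and let $V_1,\dots,V_r$ be $\FF_p$-spaces of order $a$, with $3\le a<M$. Let $N\le\prod\GL(V_i)$ be normalized by a linear map $g$ which permutes the $V_i$ cyclically. Then $g$ fixes at most $\delta_ra^r$ points of $\cO(N,\bigoplus V_i)$. Here $\delta_r=(2a-2)/a^r$ if $a\le4$, while for $a\ge5$
\[\delta_2=\tfrac13,\qquad
\delta_3=\begin{cases}3/16&(p\ne3),\\0.254&(p=3),\end{cases}\qquad
\delta_r=3^{-r/2}\quad(r\ge5).\]
\end{lemma}

\begin{proof}
We may replace $g$ by its $r$-part. A vector or an element of $N$ fixed by $x\in Ng$ is determined by its first coordinate. So $f(g)=t(N;1,g)$ is at most $\sum_y|\bC_{V_1}(y)|$, summed over the $p$-regular $y\in\GL(V_1)$. For $a\le4$ this is $2a-2$. Assume now that $a\ge5$.

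Suppose that $r\ne2,p$. In a $g$-stable $N$-orbit of pairs $(y,v)$, each pair is fixed by an $r$-element $x\in Ng$. Up to conjugacy $x\in Rg$, where $R$ is a $g$-invariant Sylow $r$-subgroup of $N$. The number of $R$-classes in $Rg$ is the average of $|\bC_R(x)|$, so it is at most $|\GL(V_1)|_r\le(a-1)^{3/2}/\sqrt3$. Each $x$ accounts for at most $\lambda(\bC_N(x),V_1)\le a$ orbits. Thus $f(g)\le a(a-1)^{3/2}/\sqrt3\le3a^3/16$, which suffices.

For the other cases, let $B_i=N\cap\GL(V_i)$, $B=\prod B_i$ and $\ov N=N/B$. Let $Y$ be the image of $N$ in $\GL(V_1)$. For $y\in\ov N$, let $h(y)\le a$ be its number of fixed points on $\cO(B_1,V_1)$. If $x\in\ov Ng$ commutes with $y$, then $t(B;x,y)$ and $t(B;y,x)$ are at most $h(y)$, by Lemma~\ref{lem:t}(1). The group $K_x=\bC_{\ov N}(x)$ embeds in $Y/B_1$. If $y\in K_x$ is $p$-regular, minimality applied to $B_1\langle y\rangle$ gives $h(y)\le a/|y|$. Let $k$ be the number of $g$-stable $p$-regular classes of $\ov N$. Then
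\begin{equation}\label{eq:cyc}
f(g)\le\frac1{|\ov N|}\sum_{x\in\ov Ng}\ \sum_{\substack{y\in K_x\\ y\ p\text{-regular}}}h(y)\le a+\frac{(k-1)a}{m},
\end{equation}
where $m=3$ if $p=2$, and $m=2$ otherwise.

If $r=p$ is odd, Lemma~\ref{lem:Pi} gives $k\le\Pi(Y)\le a^{9/4}$, and $k\le(a^2-1)/2$ if $p=3$. Then \eqref{eq:cyc} gives the claim.

Let $r=2$. We claim that $f(g)\le a(k+2)/3$. For $p=2$ this is \eqref{eq:cyc}, so let $p$ be odd. Let $u_x$ be the number of $p$-elements of $K_x$. Every other $y\in K_x$ yields three pairs $(1,y)$, $(y_{p'},y_p)$ and $(y_{p'},y)$. All these pairs are distinct, and $t(B_1,V_1;\cdot,\cdot)$ takes the value $h(y)$ on each of the three. Minimality and \eqref{eq:test} therefore give
\[\sum_{y\in K_x}h(y)\le a(|K_x|+2u_x)/3.\]
Sum this over the $p$-regular $x\in\ov Ng$. Since $\sum|K_x|=k|\ov N|$ and $\sum u_x=|\ov N|$, we obtain $f(g)=t(N;g,1)\le a(k+2)/3$.

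Now $\ov N\cong Y/B_1$, so $k\le l(Y/B_1)\le l(Y)\le a-1$. If $k\le a-2$ we are done. If $k=a-1$, then $B_1$ is a $p$-group. Also $\lambda(Y,V_1)\le a$ forces the nontrivial $p$-regular elements of $Y$ to fix only $0$. They then have $h(y)=1$, and the first inequality in \eqref{eq:cyc} gives $f(g)\le2a-2\le a^2/3$.
\end{proof}

\begin{proposition}\label{prop:prim}
The linear group $H$ is primitive.
\end{proposition}

\begin{proof}
Otherwise $V=V_1\oplus\dots\oplus V_n$, where $n\ge2$ and $H$ induces a primitive permutation group $X=H/N$ on the summands. As $V$ is irreducible, $a=|V_1|\ge3$.

Let $\varphi$ be a pair in $X$. For each nontrivial orbit $\Delta$ of the abelian group $\langle\varphi\rangle$, let $r$ be the least prime dividing $|\Delta|$. Then
\begin{equation}\label{eq:prod}
t(\varphi)\le M\prod_\Delta\delta_r^{|\Delta|/r}.
\end{equation}
To see this, apply Lemma~\ref{lem:t}(2) to the orbits in turn. By Lemma~\ref{lem:t}(1), the factor belonging to $\Delta$ is at most the fixed point count of an element acting on $\Delta$ with order $r$. Split this count along the cycles of that element in the same way, and use Lemma~\ref{lem:cycle}. A fixed block contributes at most $a$.

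By \eqref{eq:test} for the stabilizer of $V_1$, we have $\sum\fix(\varphi)t(\varphi)\le|X|M$. Let $\omega(\varphi)$ be $t(\varphi)/M$, $t(\varphi)/2M$ or $0$, according as $\varphi$ fixes no block, one block or more. Then
\[\frac{\lambda(H,V)}M\le\frac12+\Sigma,\qquad\text{where }\Sigma=\frac1{|X|}\sum_\varphi\omega(\varphi)\le l(X)\max\omega.\]
It is enough to show that $\Sigma\le1/2$.

If $n\le4$, then $a\ge5$ since $H$ is not solvable. A subgroup of order $3$ has eight generating pairs, or two if $p=3$. In both cases this number times $\delta_3$ is at most $3/2$. For $X=\Sy_2,\Al_3,\Sy_3,\Al_4,\Sy_4$, we find respectively that $\Sigma$ is at most
\[\frac{3/3}2,\quad\frac{3/2}3,\quad\frac{3/2+9/6}6,\quad\frac{15/9+3}{12},\quad\frac{69/9+3}{24}.\]
None of these exceeds $1/2$.

Let $n\ge5$. If $a\ge5$ and $p\ne3$, then $\omega\le3^{-n/2}$ and $l(X)\le k(\Sy_n)\le3^{n/2}/2$.

Suppose that $a=4$, or that $p=3$ and $a\ge9$. Then $\omega\le0.254^{n/3}$, which suffices for $n\ge9$. For $n=5,6,7,8$ the possible orbit lengths give $\omega\le0.085$, $0.065$, $0.033$, $0.022$, while $l(X)\le5,7,15,22$.

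Finally let $a=3$, so that $X$ is not $3$-solvable. Here $\omega\le(2/3)^n$, which suffices for $n\ge14$. It also suffices if $n\le13$ and $\Al_n\not\le X$. Indeed, then $n\ge6$, with $l(X)\le5$ for $n\le7$, $l(X)\le11$ for $n=8$, and $l(X)\le15$ otherwise. If $\Al_n\le X$, then $N$ is trivial, $\{\pm1\}$, the group of even sign changes, or the group of all sign changes. In the proof of \eqref{eq:prod}, the group induced on each cycle is then trivial or full, with at most one exception. A trivial or full group contributes $3$ instead of $4$. Hence $\omega\le\frac43\,3^{-n/2}$. This suffices, using $l(X)\le5,7$ for $n=5,6$.
\end{proof}

\section{Tensor products}\label{sec:tensor}

By Proposition~\ref{prop:prim}, every normal subgroup of $H$ acts homogeneously. Let $Z$ be a maximal abelian normal subgroup; it is cyclic. Put $H_0=\bC_H(Z)$. By the standard structure theory of primitive linear groups, $\bF^*(H_0)$ is a central product of $Z$ and normal subgroups $T_1,\dots,T_s$ of $H$, where $\ov T_i=T_i/\bZ(T_i)$ is a chief factor of $H$. Each $T_i$ is either a product of conjugate components or \emph{of symplectic type}. The latter means an extraspecial group, or the central product of an extraspecial $2$-group with a cyclic group of order $4$. Since $H$ is not solvable, $s\ge1$.

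For $T=T_i$, let $W$ be an irreducible $T$-submodule of $V$ and $\FF_q=\mathrm{End}_T(W)$. Then $H$ preserves a decomposition $V=W\otimes_{\FF_q}U$ semilinearly. Put $w=\dim W$, $u=\dim U$, $C=\bC_H(T)\le\GL(U)$, $A=H/C$ and $\cO=\cO(C,V)$. Let $A_0=A\cap\PGL(W)$.

For $y\in A_0$, let $\nu=\nu(y)$ be the least codimension of an eigenspace of $y$ on $W\otimes\ov\FF_q$. An element of $H$ over $y$ which stabilizes $W\otimes U'$ fixes at most $|U'|^{w-\nu}$ of its vectors, as one sees by triangularizing on $U'$. Since $f(y)=t(C;1,y)$ and $l(C)<q^u$, we get
\begin{equation}\label{eq:f}
f(y)\le\sum_c|\bC_U(c)|^{w-\nu}\le M\bigl(q^{-\nu u}+q^{-(u-1)(\nu-1)-(w-1)}\bigr),
\end{equation}
where $c$ runs over the $p$-regular classes of $C$.

Let $\gamma(q)$ be the $p'$-part of $\log_pq$. An almost simple group with socle $\PSL_2(q)$ has at most $(q+1)\gamma(q)$ $p$-regular classes, and at most $4,11,11$ for $q=4,8,9$. In particular it has at most $q^2/4$.

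\begin{lemma}\label{lem:s}
We have $s=1$.
\end{lemma}

\begin{proof}
Assume that $s\ge2$.

\emph{Case 1: $w\ge3$ for every $T_i$.} Choose $T$ with $|W|$ minimal. Another $T_i$ acts faithfully on $U$, so $u\ge w$. Averaging \eqref{eq:f} over $\ov T$ gives
\[o(A_0,\cO)/M\le|\ov T|^{-1}+q^{-2}+q^{-3}.\]
If $\nu(y)\ge2$, then $f(y)/M\le q^{-2u}+q^{2-u-w}$. If $y$ is $p$-regular and $\nu(y)=1$, split off $L\otimes U$, where $L$ is a line in the large eigenspace of $y$. An element over $y$ fixes at most $q^{(w-2)m_1+m_2}$ vectors of an invariant complement, where $m_1+m_2\le u$. So Lemma~\ref{lem:t} gives $f(y)\le q^uq^{(w-2)u}=Mq^{-u}$.

Each $p$-regular class $y$ of $A_0$ lifts to $(q-1)/j(y)$ $p$-regular classes of the full preimage of $A_0$ in $\GL(W)$. Here $j(y)\le q-1$, and $j(y)=1$ if $\nu(y)=1$. By minimality $\sum1/j(y)<q^w/(q-1)$. The estimates above give $j(y)f(y)\le Mq^{-u}$ for $y\ne1$, so $\sum_{y\ne1}f(y)\le M/(q-1)$. For $q=2$ the case $\nu=1$ does not occur, and the sum is at most $(2^w-2)(2^{-2u}+2^{2-u-w})M\le15M/32$.

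Let $\gamma\le\gamma(q)$ be the $p'$-part of $|A:A_0|$. Then $\gamma\le|\ov T|/3$. Indeed, $A/A_0$ acts faithfully on $\bZ(T)$ in the symplectic case, and it is a cyclic section of $\Out(S)\wr\Sy_n$ if $\ov T=S^n$. For $q\ge3$, \eqref{eq:gal} now gives
\[\frac{\lambda(H,V)}M\le\gamma\Bigl(\frac1{|\ov T|}+\frac1{q^2}+\frac1{q^3}+\frac1{q-1}\Bigr)\le\frac13+\frac4{27}+\frac12<1.\]
For $q=2$ it gives the bound $\frac19+\frac38+\frac{15}{32}<1$.

\emph{Case 2: some $T$ has $|\ov T|=4$, or is $\SL_2(5)$ with $w=2$ and $p\ne2,5$.} We choose $T$ of the first kind if possible, and then replace it by its quaternion subgroup. Since $H$ is not solvable, $C$ contains some $T_i$ with $|\ov T_i|>4$. The orbits of $\langle-1\rangle T_i$ on nonzero vectors have length at least $8$. By \eqref{eq:gal} and \eqref{eq:orb},
\[\lambda(H,V)/M\le l(A)\,o(C,U)/|U|\le l(A)\bigl(1/8+1/|U|\bigr).\]
This is less than $1$, since $l(A)\le5$ and $|U|\ge25$ for the first kind, and $l(A)\le7$ and $|U|\ge81$ for the second.

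\emph{Case 3: neither of the above.} Then some $T$ is $\SL_2(q)$ with $w=2$ and $q\ge4$. Choose it with $q$ minimal. If $u=2$, then $C$ contains $\SL_2(q)$, and as in Case~2 we get $\lambda(H,V)/M\le2l(A)/q^2<1$.

Let $u\ge3$. By \eqref{eq:orb}, $f(1)/M\le1/5+1/|U|<1/4$. For a transvection, \eqref{eq:f} gives $f(y)/M\le q^{-1}+q^{-3}$. If $y\ne1$ is split semisimple, then $V=U\oplus U$ accordingly, and each element over $y$ fixes at most $q^{\lfloor u/2\rfloor}$ vectors in one of the two summands. Hence $f(y)=t(C;y,1)\le2q^{u+\lfloor u/2\rfloor}\le2M/q^2$. Put $d=(2,q-1)$ and average over a Borel subgroup of $\ov T$. This gives
\[\frac{o(A,\cO)}M\le\frac{5d}{4q(q-1)}+\frac2{q^2}\Bigl(1-\frac d{q-1}\Bigr).\]
The right side is at most $1/l(A)$. The closest case is $q=5$, where it is $0.165$ and $l(A)\le6$. This contradicts Lemma~\ref{lem:key}.
\end{proof}

From now on $T=T_1$.

\begin{lemma}\label{lem:n}
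The group $T$ is quasisimple or of symplectic type.
\end{lemma}

\begin{proof}
Otherwise $T=E_1\cdots E_n$ with $n\ge2$ and $E_i/\bZ(E_i)\cong S$. Let $N$ be the kernel of the action of $H$ on the $E_i$. In this proof we define $W,q,w,U,C$ and $A=N/C$ from $E_1\trianglelefteq N$. Then $l(A)<q^w$ and $l(A)\le|S|/8$. By \eqref{eq:gal} and \eqref{eq:orb},
\[\lambda(H,V)/M\le l(H/N)\,l(A)\,\rho,\qquad\rho=o(E_2\cdots E_n,U^{w-1})/|U|^{w-1}.\]

Let $n\ge3$. Each nontrivial element of $E_2\cdots E_n$ has a fixed space of index at least $q^{w^{n-2}}$ in $U$. So $\rho\le|S|^{1-n}+q^{-w^{n-2}(w-1)}$. As $l(H/N)\le2^{n-1}$, the first term contributes at most $1/120$. The second contributes at most $1/2$, unless $(n,w)=(3,2)$. In that case $l(H/N)\le3$ and $l(A)\le q^2/4$, so it contributes at most $3/4$.

Let $n=2$. Then $p$ is odd, by \eqref{eq:gal} and minimality, and $p$ divides $|S|$. Also $\rho\le o(E_1,W^{w-1})/|W|^{w-1}$, and we need $2l(A)\rho\le1$. If $w=2$, then either $E_1=\SL_2(q)$ and $\rho\le2/q^2$, or $E_1=\SL_2(5)$, $q=9$ and $\rho\le3/81$. Both suffice.

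Let $w\ge3$. If $E_1$ contains no transvection, then $\rho\le|S|^{-1}+q^{2-2w}$, and $2l(A)\rho\le1/4+2/q<1$. Otherwise $E_1$ is $\SL_w(q)$, $\Sp_w(q)$ or $\mathrm{SU}_w(\sqrt q)$, by the classification of irreducible groups generated by transvections (see~\cite{Kan}). By Witt's lemma it has at most $q^3/2$ orbits on $W^2$. Then $2l(A)\rho\le q^{3-w}\le1$.
\end{proof}

\section{Groups of symplectic type}\label{sec:symp}

\begin{proposition}\label{prop:symp}
The group $T$ is not of symplectic type.
\end{proposition}

\begin{proof}
Suppose that it is, with $|\ov T|=e^2$ and $e=r^m$ for a prime $r$. In this proof $q$ is the order of the field generated by $Z$, so that $|Z|<q$ and $M\ge q^e$. Put $N=ZT$, $\cO=\cO(N,V)$ and $X=H/\bC_H(\ov T)$. Then $X$ is an irreducible group of symplectic similarities of $\ov T$, and it is not $p$-solvable. If $r=2$ and $4\nmid|Z|$, it preserves a quadratic form. The group $\bC_H(\ov T)/N$ acts faithfully on $Z$ and trivially on $T'$. So its order $g$ is at most $\min(|Z|/r,\log_pq)$.

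A subgroup $D\le N$ fixes a nonzero vector only if $D\cap Z=1$, and then $|\bC_V(D)|=M^{1/|D|}$. Let $n_1\le r(e^2-1)$ be the number of noncentral elements of order $r$ in $N$. Let $n_2\le n_1^2$ count the pairs generating such a $D$ of order $r^2$. Then
\begin{equation}\label{eq:N}
|\cO|\le k(N)+\frac{M+(r+1)n_1M^{1/r}+n_2M^{1/r^2}}{|Z|e^2}.
\end{equation}
By \eqref{eq:gal} we have $l(X)>M/(g|\cO|)$. We begin with the cases where this is impossible.

If $e=r\ge5$, then \eqref{eq:N} gives $l(X)>r^3/2$. But $X\cap\SL_2(r)$ is $\SL_2(r)$ or $\SL_2(5)$, so $k(X)\le(r-1)(r+4)$.

If $e=9$, we get $l(X)>100$. But nonsolvable subgroups of $\mathrm{PSp}_4(3)$ have at most $20$ classes, so $k(X)\le80$.

If $e=8$, then $X$ is almost simple with at most $30$ classes. For $M\ge5^8$ we get $l(X)>45$. Otherwise $M=3^8$, with $k(N)=65$, $n_1\le70$ and $n_2\le2520$. Then $l(X)>15$. But the nonsolvable irreducible subgroups of $\mathrm O_6^\pm(2)$ have at most $13$ $3$-regular classes.

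If $e=16$, then $n_1\le270$ or $q\ge5$, and we get $l(X)>400$. Let $E$ be the product of the components of $X$. In $\Sp_8(2)$, the normalizer of a subgroup of odd order induces a solvable group on that subgroup. Hence $E\ne1$. If $\ov T$ is not homogeneous for $E$, then $X$ lies in $\Sp_4(2)\wr\Sy_2$ or $\GL_4(2).2$, and $k(X)\le2\cdot11^2$. If it is homogeneous and $E$ is $\SL_2(4)$ or $\SL_2(16)$, then $k(\bC_X(E))\le15$ and $k(X/\bC_X(E))\le17$. In the remaining cases $k(\bC_X(E))\le3$, and $X/\bC_X(E)$ is almost simple or has socle $\Al_5\times\Al_5$, with at most $98$ classes. Thus $k(X)<300$.

Next let $e=4$. Then $X$ is $\Al_5$, $\Sy_5$, $\Al_6$ or $\Sy_6$, and $p\in\{3,5\}$. Take $y\in H_0/N$ of order $5$. An element $x$ over $y$ has $\bC_N(x)=Z$, and $x$ and a suitable conjugate generate a group containing $-1$. Hence $f(y)\le|Z|+M^{1/2}$, and Lemma~\ref{lem:key} gives
\[M<g\,l(X)\bigl(|\cO|+4|Z|+4M^{1/2}\bigr)/5.\]
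Here $(n_1,n_2)$ is $(30,360)$ if $4$ divides $|Z|$, and $(10,0)$ otherwise. If $M=81$, then $|\cO|\le28$ and $l(X)\le5$, so the right side is at most $72$. If $M=625$, then $|\cO|\le137$ and $l(X)\le11$, so it is at most $557$. Otherwise $M\ge3^8$, and it is less than $0.6M$.

We are left with $m\ge2$ and $e\ge25$. The count behind \eqref{eq:N} shows that at most $5M^{1/2}$ points of $\cO$ lie over nonregular $N$-orbits. Let $y\in X_0=H_0/N\le\Sp_{2m}(r)$ have prime order $j\ne p$. The number of $y$-stable $N$-orbits on $V$ is the average of $|\bC_V(x)|$ over the elements $x$ above $y$.

Let $\chi(x)$ be the Brauer character value, defined up to a root of unity, of $x$ on an absolutely irreducible constituent for $T$. The action of $x$ on the endomorphism algebra shows that $|\chi(x)|$ is $0$ or $\tau e$, where $(\tau e)^2=|\bC_{\ov T}(y)|$. The average of $|\chi(x)|^2$ is $1$, so $\chi(x)\ne0$ with probability $(\tau e)^{-2}$. If $\chi(x)=0$ or $x^j\notin Z$, then $|\bC_V(x)|\le M^{1/2}$. Otherwise $|\bC_V(x)|\le M^{\sigma}$ with $\sigma=(1+(j-1)\tau)/j$. In this last case $\tau\le r^{-1/2}$. For $r=2$ we even have $\tau\le1/2$, because $|\chi(x)|$ is an integer if $j=2$, and $[\ov T,y]$ is nondegenerate if $j$ is odd. Therefore
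\begin{equation}\label{eq:big}
f(y)/M\le(\tau e)^{-2}M^{\sigma-1}+6M^{-1/2}.
\end{equation}
The right side is largest when $j$ is least and $\tau$ is greatest. So we may take $\tau=1/2$ for $r=2$ and $\tau=r^{-1/2}$ for odd $r$, with $j=3$ if $p=2$ and $j=2$ otherwise. By \eqref{eq:gal} and \eqref{eq:N},
\[\lambda(H,V)/M\le2e^{-2}+\gamma(q)\,k(X_0)\max_yf(y)/M.\]
We show that the last term is less than $1/2$.

The group $\bF(X_0)$ has order prime to $r$, so $k(\bF(X_0))\le e^2$ and $k(X_0)\le e|X_0|^{1/2}$. For odd $r$ this gives $k(X_0)\le r^{m^2+3m/2}$, which suffices by \eqref{eq:big}. The closest case is $e=27$ and $M=4^{27}$, where $k(X_0)<2.8\cdot10^6$ and $f(y)/M<1.6\cdot10^{-7}$.

Let $r=2$, so that $m\ge5$. If $X$ is not almost simple, it preserves a direct decomposition, a tensor decomposition or a field extension. By~\cite[Chapter 4]{KL} we then have $|X|<2^{m^2+m+1}$, and $|X|<2^{27}$ if $m=5$. If $X$ is almost simple, then $k(X_0)\le|X|^{0.41}$. In both cases $k(X_0)\le2^{0.41(2m^2+m)}$. This suffices unless $M=3^{32}$. In that case $X\le\mathrm O_{10}^\pm(2)$, so $k(X_0)<4.2\cdot10^5$, while $f(y)/M<7.4\cdot10^{-7}$.
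\end{proof}

\section{Quasisimple groups and the proof of Theorem~\ref{thm:mod}}\label{sec:simple}

Now $T$ is quasisimple, and we return to the notation of Section~\ref{sec:tensor}. The group $A$ is almost simple, and $p$ divides the order of its socle $S$. The group $C/Z$ acts faithfully on $Z$ by field automorphisms. Put
\[\kappa=l(A),\qquad c=l(C)<|U|,\qquad o=o(A,\cO).\]
By Lemma~\ref{lem:key}, the inequality $\kappa o\le M$ gives a contradiction.

Suppose first that $T=\SL_d(q)$ and $V$ is its natural module. Then $H/T$ embeds in $\GaL_1(q)$, and \eqref{eq:gal} gives
\[\lambda(H,V)\le l(H/T)\lambda(T,V)\le(q-1)(q^{d-1}+q^{d-2})<M.\]
We exclude this case from now on.

If $L\le T$ stabilizes an orbit $v^C$, it acts on this orbit through a section of $C$. Since $C'$ is a cyclic $p'$-group, it follows that
\begin{equation}\label{eq:fix}
\text{$\bO^{p'}(L')$ and every perfect subgroup of $L$ fix $v$.}
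\end{equation}
Let $P$ be the least index of a subgroup of $A$ not containing $S$. There are $c$ points of $\cO$ over $0$. By \eqref{eq:fix}, all other points lie in orbits of length at least $P$.

\begin{lemma}\label{lem:crit}
Each of the following conditions implies $\kappa o\le M$.
\begin{enumerate}
\item[(a)] $\kappa/P\le1/2$.
\item[(b)] $C\ne1$ and $\kappa c/M+\kappa/(2P)\le1$.
\item[(c)] $C=1$ and $\kappa(1+(M-1)/P)\le M$.
\item[(d)] $C=1$ and $\kappa(|K|^{-1}+(1-|K|^{-1})p^{-2})\le1$ for some $p'$-subgroup $K$ of $S$.
\item[(e)] There are a perfect subgroup $1\neq L\le T$ and numbers $P_2,\mu$ such that every subgroup of $A$ of index less than $P_2$ contains a conjugate of the image of $L$, $\max(c,|\bC_V(L)|)\le M/\mu$, and $\kappa(1/P_2+1/\mu)\le1$.
\end{enumerate}
\end{lemma}

\begin{proof}
We have $o\le c+(|\cO|-c)/P$ and $|\cO|\le M$, which gives (c). The group $C$ has a regular orbit on $U^2$, hence on $V$. So $M>P|C|\ge Pc$, which gives (a). For (b), note that $|\cO|-c\le M/2$. This is clear if $C=Z$, and otherwise \eqref{eq:orb} gives $|\cO|\le M/3+|U|\le M/2$. For (d), count the orbits of $K$ on $V$: its nontrivial elements have determinant $1$, so their fixed spaces have codimension at least $2$. For (e), at most $\lambda(C,\bC_V(L))\le\max(c,|\bC_V(L)|)$ orbits have length less than $P_2$, by \eqref{eq:fix} and minimality.
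\end{proof}

We need the following result of Garzoni and Gill~\cite[Theorem 1.2 and Section 2]{GG}.

\begin{theorem}\label{thm:GG}
Let $B$ be an almost simple primitive group of degree $n$ with socle $S$ and $k(B)\ge n/2$. Then $S$ is alternating, or $S=\PSL_d(Q)$, or $S$ is a Mathieu group or one of
\[\PSU_3(3),\quad\PSU_4(2),\quad\PSU_4(3),\quad\Sp_6(2),\quad\Sp_8(2),\quad\Omega_8^\pm(2).\]
For these last twelve groups the triples $(B,n,k(B))$ are listed in~\cite[Table~1]{GG}, and $k(B)\le5n/4$. If $S=\PSL_d(Q)$ is not isomorphic to $\PSL_4(2)$ or to $\PSL_2(Q)$ with $Q\in\{5,7,9,11\}$, then $B\le\mathrm P\GaL_d(Q)$ acts on points or hyperplanes.
\end{theorem}

If $L\le A$ does not contain $S$, then $L$ lies in a maximal subgroup of $B=LS$ not containing $S$, say of index $n$. The inequality $l(A)\le|A:B|\,l(B)$, which follows from Frobenius reciprocity, gives
\begin{equation}\label{eq:ratio}
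\kappa/|A:L|\le l(B)/|B:L|\le l(B)/n.
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:mod}]
By \eqref{eq:ratio} and Lemma~\ref{lem:crit}(a), we need only consider the groups $S$ in Theorem~\ref{thm:GG}. The letters (a)--(e) refer to Lemma~\ref{lem:crit}.

\medskip
(1) \emph{The twelve individual groups.} We may assume $1/2<\kappa/P\le5/4$. Counting $p$-regular classes in \eqref{eq:ratio}, we see that this excludes $p=2$ unless $S=M_{24}$. It also excludes $p=3$ for the three unitary groups and $\Sp_6(2)$. In the remaining cases the minimal degrees give $M\ge28\kappa$ and $|U|^{w-1}\ge3\kappa$. The closest case is $M_{11}$ on $\FF_3^5$, with $\kappa=8$. So (b) applies if $C\ne1$.

If $C=1$, then (c) applies whenever $\kappa/P\le27/28$. This leaves $M_{12}$ with $p=5,11$, $M_{24}$ with $p=11,23$, and $\Sp_6(2)$ with $p=7$. Here $\kappa\le21,26,30$ respectively, and (d) applies with $|K|=432,2^{10},2^9$.

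\medskip
(2) \emph{$S=\Al_n$ with $n\ge7$.} We use (e), with $L$ covering $\Al_{n-j}$. The values of $P_2$ come from~\cite[Theorem 5.2A]{DM}. The values of $\mu$ come from the minimal degrees of $L$ and $T$. Recall that a nontrivial projective representation of $\Al_i$ has degree at least $i-2$ if $i\ge9$~\cite[Proposition 5.3.7]{KL}. For $n\le10$ we take $j=1$ and the following values.
\[
\begin{array}{c|c|c|c|c}
n&p&\kappa\le&P_2&\mu\\\hline
7&2;\ 3;\ 5;\ 7&6;\ 9;\ 13;\ 14&15&16;\ 81;\ 400;\ 400\\
8&2&8&15&64\\
8&\text{odd}&12\ (\Al_8);\ 21\ (\Sy_8)&15;\ 28&400\\
9&2;\ \text{odd}&10;\ 30&36&16;\ 3^6\\
10&2;\ \text{odd}&12;\ 42&45&2^7;\ 3^7
\end{array}
\]
The second row uses the exclusion of the natural module of $\SL_4(2)$. For $n\ge11$, take $j=\lfloor n/3\rfloor-1$, $\mu=2^{n-j-2}$ and $P_2=\binom n{j+1}$, except that $P_2=462$ for $n=12$. Then $k(\Sy_n)(1/P_2+1/\mu)<0.8$.

\medskip
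(3) \emph{Small linear groups.} In each row of the next table, (b) applies if $C\ne1$. The last column deals with $C=1$.
\[
\begin{array}{c|c|c|c|c|l}
S&p&\kappa\le&\kappa/P\le&c/M\le&C=1\\\hline
\Al_5&2&4&4/5&1/16&\text{(c)},\ M\ge16\\
\Al_5&3&5&1&8/81&\text{(d)},\ |K|=10\\
\Al_5&5&6&6/5&1/25&\text{(d)},\ |K|=12\\
\Al_6&2&5&5/6&1/16&\text{(c) if }M>16\\
\Al_6&3&11&7/6&1/27&\text{see below}\\
\Al_6&5&11&11/6&4/625&\text{(d)},\ |K|=36\\
\PSL_2(7)&2&4&4/7&1/16&\text{(c)},\ M\ge64\\
\PSL_2(7)&3&7&7/8&1/81&\text{(c)},\ M\ge243\\
\PSL_2(7)&7&8&8/7&1/49&\text{(d)},\ |K|=24\\
\PSL_2(11)&\ne11&9&3/4&1/81&\text{(c)},\ M\ge243\\
\PSL_2(11)&11&12&12/11&1/121&\text{(d)},\ |K|=60\\
\PSL_2(13)&\ne13&11&11/14&1/81&\text{(c)},\ M\ge243\\
\PSL_3(4)&\ne2&44&22/21&1/243&\text{see (4)}
\end{array}
\]
If $S=\Al_6$ and $M=16$, then $o=2$, which suffices.

Let $S=\Al_6$, $p=3$ and $C=1$. A subgroup of $A$ of index less than $2\kappa$ contains a Sylow $3$-subgroup, or a member of one of two classes of subgroups $\Al_5$. The former fixes $|U|$ vectors, and the latter fix at most $M/81$. So there are at most $|U|+2(M/81-1)$ orbits of length less than $2\kappa$. This is at most $M/22$, since either $M=81$ and $|U|=3$, or $|U|\le M/81$. Hence $\kappa o\le M$.

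\medskip
(4) \emph{The remaining groups $\PSL_d(Q)$ with $p\nmid Q$.} By~\cite{GS}, $S$ is generated by $\max(3,d)$ conjugates of any nontrivial element $y$. Hence $\nu(y)\ge\nu_0=\lceil w/\max(3,d)\rceil$. A nontrivial element of $C$ fixes at most $|U|^{1/2}$ vectors of $U$, and $w-\nu_0\ge4$ in all the present cases. Averaging the first inequality of \eqref{eq:f} over $S$ therefore gives
\[o/M\le|S|^{-1}+\epsilon|U|^{-\nu_0},\]
where $\epsilon=1$ if $C=1$, and $\epsilon=4/3$ otherwise. We check that this is at most $1/\kappa$.

Let $d=2$, so that $Q=8$ or $Q\ge16$, and $w\ge(Q-1)/(2,Q-1)$. Write $Q=r^i$ with $r$ prime. For odd $p$ we have $\kappa\le(Q+2)i$, with $\kappa\le Q$ if $i=1$, and $\kappa\le11$ if $Q=8$. Together with $|U|\ge3$ these bounds suffice. For $p=2$ we have $\kappa\le i_{2'}(3Q+17)/8$, and $\kappa\le7$ if $Q=17$. Moreover $M\ge2^{Q-1}$ unless $Q\equiv\pm1\pmod8$, and $|U|\ge4$ if $C\ne1$. These bounds suffice as well. The closest cases are $Q=17,19,25$.

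Let $d\ge3$. By~\cite{SZ} we have $w\ge(Q^d-1)/(Q-1)-d$, with two exceptions here: $w\ge26$ for $\PSL_4(3)$, and $w\ge15$ for $\PSL_3(4)$ with $C=1$. The bound $\kappa\le2.5\,Q^{d-1}|\Out(S)|_{p'}$, from~\cite[Proposition 3.6]{FG}, suffices except for $\PSL_3(4)$ and for $\PSL_3(3)$ with $p=2$. For these we use $\kappa\le44$ and $\kappa\le7$.

\medskip
(5) \emph{The remaining groups $\PSL_d(Q)$ with $p\mid Q$.} Put $d'=(d,Q-1)$. Counting restricted highest weights gives
\[l(B)\le\gamma(Q)\,Q^{d-2}(Q-1+d')\qquad\text{for }S\le B\le\mathrm P\GaL_d(Q).\]
Suppose that $|A:L|<2\kappa$ and $S\not\le L$. By \eqref{eq:ratio} and Theorem~\ref{thm:GG}, $L\cap S$ lies in the stabilizer $R\le S$ of a point or a hyperplane. Its index in $R$ is less than $2\gamma(Q)(Q-1+d')/(Q+1)$. On the other hand, a subgroup of $R$ whose derived subgroup does not contain $\bO^{p'}(R)$ has index at least $(Q-1)/d'$, $2Q/3$ or $Q^2$, according as $d=2$, $d=3$ or $d\ge4$. So $(L\cap S)'$ contains $\bO^{p'}(R)$.

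By \eqref{eq:fix}, each orbit of length less than $2\kappa$ therefore has a point lying over the fixed space of a given Sylow $p$-subgroup of $T$. That space is isomorphic to $U$, since the Sylow subgroup has a one-dimensional fixed space on $W$. Thus
\[o\le\lambda(C,U)+M/(2\kappa)\le|U|+M/(2\kappa).\]
It remains to see that $2\kappa\le|U|^{w-1}$.

As $V$ is not the natural module,~\cite[Section 5.4]{KL} gives $|U|^{w-1}\ge Q^{d+1}$ for $d\ge3$. This suffices, because $\kappa\le4\gamma(Q)Q^{d-1}$, and $\kappa\le2^{d-1}$ if $Q=2$. For $d=2$ it gives $|U|^{w-1}\ge Q^{3/2}$ if $Q$ is a square, and $|U|^{w-1}\ge Q^2$ otherwise. This suffices too, because $\kappa\le(Q+1)\gamma(Q)$, and $Q=8$ or $Q\ge13$.

\medskip
In every case $\kappa o\le M$. This contradicts Lemma~\ref{lem:key} and proves the theorem.
\end{proof}

\section{Nilpotent injectors and the number of conjugacy classes}\label{sec:inj}

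We now drop the notation of the minimal counterexample. For a group $H$ acting on $V$, put $k(H,V)=\sum_vk(H_v)$, summed over orbit representatives. This is $\lambda(H,V)$ for a prime not dividing $|H|$, so Lemma~\ref{lem:t} applies to it.

\begin{proposition}\label{prop:mixed}
Let a finite group $H$ act faithfully on $V=\bigoplus_{p\in\pi}V_p$, where $V_p$ is a finite elementary abelian $p$-group. Write $V_{p'}$ for the sum of the $V_r$ with $r\ne p$. Then
\[k(H,V)\le|V|\prod_{p\in\pi}|\bC_H(V_{p'})|_p.\]
\end{proposition}

\begin{proof}
We use induction on $|\pi|$, the empty case being trivial. Fix $p\in\pi$, and put $C=\bC_H(V_p)$ and $U=V_{p'}$. The number $k(H,V)$ counts the $H$-orbits on triples $(h,v,u)$ in which $h$ fixes $v\in V_p$ and $u\in U$. Send such a triple to $(Cx,v)$, where $Cx$ is the $p'$-part of $Ch$. By Theorem~\ref{thm:mod}, the images fall into at most $|V_p|$ orbits.

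Fix $(Cx,v)$, and let $R/C$ be a Sylow $p$-subgroup of its stabilizer in $H/C$. Each orbit of triples above $(Cx,v)$ contains a triple $(h,v,u)$ with $h\in Rx$. By Lemma~\ref{lem:t}(1), there are at most $k(R,U)$ such orbits.

The group $D=\bC_R(U)$ meets $C$ trivially, so it is a $p$-subgroup of $\bC_H(U)$. Hence
\[k(R,U)\le k(D)\,k(R/D,U)\le|\bC_H(V_{p'})|_p\;k(R/D,U).\]
For $r\in\pi\setminus\{p\}$, the $r$-part of $|\bC_{R/D}(U_{r'})|$ equals $|\bC_C(U_{r'})|_r=|\bC_H(V_{r'})|_r$, because $R/C$ and $D$ are $p$-groups. Applying induction to $R/D$ completes the proof.
\end{proof}

For solvable $H$ this argument needs only the coprime $k(GV)$ theorem, and it leads to Yan's answer to Thompson's question~\cite{Yan}. Theorem~\ref{thm:mod} is what allows arbitrary composition factors.

\begin{proof}[Proof of Theorem~\ref{thm:inj}]
Put $F=\bF(G)$, $H=G/F$ and $V=\Irr(F/\Phi(F))$. Since $G$ is constrained, $H$ acts faithfully on $V$. By Gallagher's inequalities~\cite{Gal},
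\[k(G)\le|\Phi(F)|\,k(G/\Phi(F))\le|\Phi(F)|\,k(H,V).\]
For each prime $p$ dividing $|F|$, let $S_p$ be a Sylow $p$-subgroup of $\bC_G(\bO_{p'}(F))$. By coprime action, $|S_p|=|F|_p\,|\bC_H(V_{p'})|_p$. So Proposition~\ref{prop:mixed} gives $k(G)\le\prod_p|S_p|$.

For $p\ne r$ we have $[S_p,S_r]\le\bC_G(F)\le F$. Hence the subgroups $FS_p=S_p\times\bO_{p'}(F)$ normalize one another, and so do their Sylow subgroups $S_p$. Their product is a nilpotent subgroup of order $\prod_p|S_p|$ which contains $F$. It therefore lies in a conjugate of $I$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:pi}]
Let $E$ be the product of the components of $G$, and put $C=\bC_G(E)$. Then $C$ is constrained, and $k(C)\le|C|_\pi$ by the preceding proof. The socle of $G/C$ is isomorphic to $E/\bZ(E)=S_1\times\dots\times S_n$, which is a $\pi$-group. The kernel of the action of $G/C$ on the $S_i$ has a normal series with almost simple factors $A_i$, where $A_i$ has socle $S_i$. Therefore
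\[k(G/C)\le2^n\prod_ik(A_i)\le\prod_i|S_i|\le|G/C|_\pi,\]
and $k(G)\le k(C)\,k(G/C)\le|G|_\pi$.
\end{proof}

By Theorem~\ref{thm:inj}, a group with no nilpotent subgroup of order at least $k(G)$ must have a component. The example of $\PGL_2(11)$ suggests the following question.

\begin{question}
Suppose that no component of a finite group $G$ has a quotient $\PSL_2(q)$. Does $G$ have a nilpotent subgroup of order at least $k(G)$?
\end{question}

\end{document}
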